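\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\md}{\mathrm{md}}
\newcommand{\comp}{\mathrm{comp}}
\newcommand{\tLD}{\tau_{\mathrm{LD}}}
\newcommand{\Clique}{\mathsf{Clique}}
\newcommand{\Dense}{\mathsf{Dense}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

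\title{Worst-case hardness of low-degree algorithms\\ for planted $o(\sqrt n)$-cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A clique of size $k=\lambda\sqrt n$ planted in an Erd\H{o}s--R\'enyi graph can be found in time $n^{O(\log(1/\lambda))}$ for small $\lambda$, and no polynomial-time algorithm is known for $k=o(\sqrt n)$. Lower bounds on the degree of polynomial tests cannot explain this threshold: for every fixed $\lambda$, tests of arbitrarily slowly growing degree succeed. We explain it, for such tests, by a reduction from the \emph{worst-case} clique problem. Suppose a polynomial of degree $a\log n$ is computed by a circuit of size $n^a$ and has advantage greater than $k^2/n$, about $\sqrt2$ times that of the edge count. We show that $t$-Clique on arbitrary $m$-vertex graphs then has circuits of size $m^{O(a)}$, where $t\to\infty$ as $\lambda\to0$. The polynomial need not be symmetric, and the circuit is unrestricted.

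Consequently, if $\mathrm{FPT}\ne\mathrm{W}[1]$ non-uniformly, then $\Theta(\sqrt n)$ is the exact threshold for polynomial-time tests of logarithmic degree. A corresponding lower bound holds for estimating the clique. Some assumption is necessary, since the conclusion fails if $\mathrm{FPT}=\#\mathrm{W}[1]$. We further show that the optimal exponent of such tests is $\Theta(\log(1/\lambda))$, unless cliques of size $O(\log n)$ can be detected by circuits of size $n^{o(\log n)}$. For low-degree tests, this conditionally answers a question of Kunisky and Mao (2026) up to a constant factor.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

\subsection{Planted clique problem}

We encode a graph on $[n]$ by a vector $X\in\{\pm1\}^{\binom{[n]}2}$, with $+1$ marking an edge. Let $\QQ=\QQ_n$ be the uniform distribution. Let $\PP=\PP_{n,k}$ be the distribution obtained from $\QQ$ by choosing a uniformly random $k$-set $C$ and setting all entries inside $C$ to $+1$. The \emph{detection} problem is to tell $\PP$ from $\QQ$, and the \emph{recovery} problem is to estimate $C$. Throughout, logarithms are base $2$ and
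\[
\lambda=\frac{k}{\sqrt n},\qquad s=\log\frac1\lambda .
\]

Exhaustive search solves both problems in time $n^{O(\log n)}$ once $k\ge(2+\varepsilon)\log n$. The known polynomial-time algorithms all need $k=\Omega(\sqrt n)$. Message passing runs in nearly linear time for $\lambda>e^{-1/2}$ \cite{DM15}. Smaller constants are reached by guessing $O(s)$ clique vertices, which takes time $n^{O(s)}$ \cite{AKS98}. Two basic questions are open: whether the exponent must diverge as $\lambda\to0$, and whether the hardness of planted clique can be based on a worst-case assumption.

\subsection{Fine-grained complexity of low-degree algorithms}

Kunisky and Mao \cite[Question 1.2]{KM26} ask for the best runtime exponent $\tau(\lambda)$ at each fixed $\lambda$. Their upper bounds come from low-degree polynomials of $X$, namely signed counts of graphs of bounded treewidth. They also show that any sufficiently rich family of connected graphs gives a successful statistic, so the difficulty lies entirely in evaluating one. This suggests looking for better polynomials, or for faster ways to evaluate them. We study the limits of both approaches together.

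\begin{definition}[Cost]\label{def:cost}
Let $a\ge1$. A function $f:\{\pm1\}^{\binom{[n]}2}\to\ZZ$ has \emph{cost at most $a$} if it agrees with a real polynomial of degree at most $a\log n$ and is computed by a Boolean circuit with at most $n^a$ gates.
\end{definition}

Bounded cost thus means logarithmic degree and polynomial circuit size. The circuit may use color coding, fast matrix multiplication, or any other method. We do not require $f$ to be invariant under relabeling the vertices, and color-coded statistics are in fact not invariant.

We measure success in the way that is standard for low-degree algorithms \cite{Hop18,KWB22}. For nonconstant $f$, put
\[
\sigma(f)=\sqrt{\Var_\QQ f},\qquad \Adv_k(f)=\frac{|\E_\PP f-\E_\QQ f|}{\sigma(f)} .
\]
A sequence $f=f_n$ \emph{strongly separates} $\PP$ from $\QQ$ if $\Var_\PP f+\Var_\QQ f=o((\E_\PP f-\E_\QQ f)^2)$. This requires $\Adv_k(f)\to\infty$. For comparison, the edge count has advantage $(1+o(1))\lambda^2/\sqrt2$ when $k\to\infty$.

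\begin{definition}
For fixed $\lambda>0$, let $\tLD(\lambda)$ be the infimum of all $a$ such that some sequence of functions of cost at most $a$ strongly separates $\PP_{n,\lfloor\lambda\sqrt n\rfloor}$ from $\QQ_n$.
\end{definition}

The results of \cite{KM26}, recalled in Theorem~\ref{thm:KM}, give
\begin{equation}\label{eq:upper}
\tLD(\lambda)\le2\log\frac1\lambda+O(1)\qquad(0<\lambda\le1).
\end{equation}

\subsection{Summary of prior lower bounds}

\paragraph{Degree lower bounds}
The low-degree method shows that polynomials of degree $o(\log^2n)$ fail when $k\le n^{1/2-\varepsilon}$ \cite{Hop18,BHK19}; see \cite{SW22,SW25} for recovery. It ignores the time needed to evaluate a polynomial. The sum of all monomials involving $\lceil 8s\rceil$ vertices has degree $O(s^2)$ and large advantage when $s$ is large and $k\gg s$. So this method does not even exclude $\tLD(\lambda)\le2$ for all $\lambda>0$. At logarithmic degree it says nothing until $k\le\sqrt n/2^{\Omega(\sqrt{\log n})}$.

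\paragraph{Convex relaxations}
The Lov\'asz--Schrijver hierarchy needs $\Theta(s)$ rounds \cite{FK03}. Sum-of-squares of degree $d$ fails for $k\le n^{1/2-O(\sqrt{d/\log n})}$ \cite{BHK19}, and degree four was recently shown to fail for a constant $\lambda$ \cite{XFQT26}. These results concern particular relaxations and do not bound the cost of other statistics.

\paragraph{Reductions}
Reductions relate several forms of the planted clique conjecture \cite{HS24}. Under that conjecture, counting edges is an asymptotically optimal efficient test for $k\le n^{1/2-\varepsilon}$ \cite{NR25}. These results start from average-case assumptions. Worst-case to average-case reductions are known for \emph{exactly counting} cliques and other subgraphs \cite{GR18,BBB19,DLW20}, but a test need not compute any prescribed count.

\subsection{Main results}

Our main theorem is an unconditional reduction from the following worst-case problems.

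\begin{definition}
The input is a $t$-partite graph $\Gamma$ with parts $\Gamma_1,\dots,\Gamma_t$ of size $m$. It is a yes-instance if it contains a clique on $t$ vertices. The no-instances are as follows.
\begin{itemize}
\item $\Clique(t,r)$, for $1\le r<t$: every clique of $\Gamma$ has at most $t-r$ vertices.
\item $\Dense(t)$: every set with at most one vertex in each part spans fewer than $t^2/64$ edges.
\end{itemize}
\end{definition}
\noindent In particular, $\Clique(t,1)$ is the usual $t$-Clique problem in its equivalent partite form.

\begin{theorem}[Detection]\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $1\le k\le\sqrt n$, $s=\log(\sqrt n/k)$, and $1\le a\le cs$. Suppose that some $f$ of cost at most $a$ has
\[
\Adv_k(f)>\frac{k^2}{n}.
\]
Then, for $m\le n^{1/50}$, the following problems have circuits of size $n^{12a}$:
\begin{enumerate}
\item[(i)] $\Clique(t,r)$, whenever $(t+a)\,t/r\le cs/\sqrt{\log s}$;
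\item[(ii)] $\Dense(t)$, whenever $16\le t\le cs$.
\end{enumerate}
\end{theorem}

For recovery we follow \cite{SW22} and put each vertex in $C$ independently with probability $k/n$. The task is to estimate $\1\{1\in C\}$. The squared correlation coefficient $\Corr^2$ is the fraction of the trivial mean squared error saved by the best affine function of $f$. For the degree of vertex $1$, it is of order $k^3/n^2$.

\begin{theorem}[Recovery]\label{thm:recovery}
Theorem~\ref{thm:main} remains true if the hypothesis on $\Adv_k(f)$ is replaced by
$\Corr^2(f(X),\1\{1\in C\})>16k^3/n^2$ in this model.
\end{theorem}

We apply these reductions under three hypotheses, each stated for circuits. The first is the basic assumption of parameterized complexity.

\begin{conjecture}[{Non-uniform $\mathrm{FPT}\ne\mathrm{W}[1]$}]\label{conj:W}
For every $a$ there is a $t$ such that $\Clique(t,1)$ has no circuits of size $O(m^a)$.
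\end{conjecture}

\begin{corollary}[The $\sqrt n$ threshold]\label{cor:W}
Assume Conjecture~\ref{conj:W}. For every $a\ge1$ there is a $\lambda_0>0$ such that, for infinitely many $n$, every nonconstant $f$ of cost at most $a$ and every $k\le\lambda_0\sqrt n$ satisfy
\[
\Adv_k(f)\le\frac{k^2}n,\qquad \Corr^2(f(X),\1\{1\in C\})\le\frac{16k^3}{n^2}.
\]
Hence $\tLD(\lambda)\to\infty$ as $\lambda\to0$. If $k=o(\sqrt n)$, then no sequence of polynomial-time computable polynomials of degree $O(\log n)$ has advantage bounded away from zero.
\end{corollary}

Up to the difference between detecting and counting cliques, the assumption is necessary.

\begin{proposition}\label{prop:converse}
Suppose there is an $a$ such that, for every $t$, circuits of size $O_t(m^a)$ count the $t$-cliques of an $m$-vertex graph. Then $\tLD$ is bounded.
\end{proposition}

The second hypothesis says that exhaustive search is optimal, up to a constant in the exponent, for \emph{some} clique size. That size may be as small as $300\log N$.

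\begin{conjecture}[Quasipolynomial hardness]\label{conj:PC}
There are $\delta>0$ and $k(N)\ge300\log N$ such that circuits of size $N^{\delta\log N}$ cannot distinguish $\PP_{N,k(N)}$ from $\QQ_N$ with error $o(1)$.
\end{conjecture}

\begin{corollary}[The optimal exponent]\label{cor:PC}
Assume Conjecture~\ref{conj:PC}. Then $\tLD(\lambda)=\Theta(\log(1/\lambda))$ as $\lambda\to0$.
\end{corollary}

For somewhat smaller cliques, a nearly optimal exponent follows from a worst-case assumption, the circuit version of the Satisfiability Hypothesis of Stearns and Hunt \cite{SH90}.

\begin{conjecture}\label{conj:SH}
For every $\eta>0$, 3-SAT with $L$ clauses has no circuits of size $O(2^{L^{1-\eta}})$.
\end{conjecture}

\begin{corollary}\label{cor:SH}
Assume Conjecture~\ref{conj:SH}. Fix $0<\beta<\alpha<1$ and let $k=\lfloor\sqrt n\,2^{-(\log n)^\alpha}\rfloor$. For infinitely many $n$, every nonconstant $f$ of cost at most $(\log n)^\beta$ has $\Adv_k(f)\le k^2/n$.
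\end{corollary}
\noindent In this regime, guessing clique vertices takes time $n^{O((\log n)^\alpha)}$.

\begin{remark}
We do not prove lower bounds for arbitrary algorithms, so the question of \cite{KM26} remains open for $\tau$ itself. The degree bound and the moment-based notion of success are both used in the proof. On the other hand, Theorem~\ref{thm:main} uses only one property of $\PP$: a monomial involving $v$ vertices has mean at most $(k/n)^v$ in absolute value. It therefore applies to any structure planted on a uniformly random $k$-set.
\end{remark}

\subsection{Proof techniques}

\subsubsection{Successful polynomials correlate with dense minors}

Write $f=\sum_T\hat f(T)X^T$, where $T$ ranges over edge sets. For a graph $H$ on $v\ge2$ vertices, none of them isolated, define
\begin{equation}\label{eq:kappa}
\kappa_H(f)=\frac1{\sigma(f)\,n^{v/2}}\sum_{T\cong H}|\hat f(T)|\in[0,1].
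\end{equation}
The advantage of $f$ is at most $\sum_H\lambda^{v(H)}\kappa_H(f)$. Only $2^{O(dv)}$ graphs on $v$ vertices have no minor of density above $d$. So a polynomial that outperforms the edge count has non-negligible $\kappa_H$ for some $H$ with a minor of density $\Omega(s)$.

\subsubsection{Querying Fourier coefficients with a worst-case instance}

We use this minor to turn $\Gamma$ into disjoint sets of vertex pairs, one for each edge of $H$. A clique of $\Gamma$ gives many copies of $H$ that use one pair from each set. We then take a mixed finite difference of $f$ at a random input, flipping the sets in all possible combinations. Only monomials that meet every set survive.

The difficulty is that $f$ may contain many other monomials with much larger coefficients. Those that survive contain a \emph{fracture} of $H$, a copy in which some vertices have been split. Because the sets are placed at random, each extra vertex lowers the probability of survival by a power of $n$. We encode $\Gamma$ redundantly, so that on a no-instance every surviving fracture has many extra vertices. The size of the finite difference then reveals the answer.

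This part of the argument does not involve planted cliques. It gives a general constraint on the Fourier spectrum of efficiently computable polynomials.

\begin{corollary}\label{cor:fourier}
Assume Conjecture~\ref{conj:W}. For every $a\ge1$ there are $\eta,h_0>0$ such that the following holds for infinitely many $n$. If $f$ is nonconstant with cost at most $a$, and $H$ has a $K_h$ minor with $h\ge h_0$, then $\kappa_H(f)\le n^{-\eta h}$.
\end{corollary}

\subsection{Related work}

\paragraph{Subgraph counting}
The closest earlier result is that of Curticapean, Dell, and Marx \cite{CDM17}: a linear combination of homomorphism counts is as hard to evaluate as its hardest term. See \cite{CN25} for a Fourier-analytic approach to induced subgraph counts. These arguments isolate a term exactly and apply to isomorphism-invariant functions. Corollary~\ref{cor:fourier} is a quantitative analogue without invariance. The hardness of evaluating particular rich signed counts is derived in \cite{KM26} from the planted clique conjecture.

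\paragraph{Techniques}
Encoding clique instances in the branch sets of a minor is a classical device \cite{Gro07,Mar10}; see \cite{CDNW24} for dense patterns. We take the term ``fracture'' from \cite{RSW21}. Inclusion--exclusion over edge sets appears in average-case reductions in \cite{DLW20}. Passing to a spread subfamily is standard in work on sunflowers \cite{ALWZ21}. Our count of graphs without dense minors follows the contraction strategy of \cite{NSTW06}, keeping track of the density and the number of edges. The grouping of vertices in Section~\ref{sec:tight} is a simple form of the graph products in \cite{MRS21}.

\paragraph{Hypotheses}
We do not use the Exponential Time Hypothesis, whose refutation was recently announced \cite{Ope26}. The uniform versions of Conjectures~\ref{conj:W} and~\ref{conj:SH} are studied as replacements for it in \cite{Mol26,MIT26}. Nor do we assume that low-degree polynomials capture all efficient algorithms, which is false in general \cite{Mao26}.

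\section{Preliminaries}

\subsection{Notation}

Graphs are simple, and $v(H)$ and $e(H)$ are the numbers of vertices and edges of $H$. We regard $T\subseteq\binom{[n]}2$ as a graph without isolated vertices, and write $X^T=\prod_{ij\in T}X_{ij}$. By Parseval's identity, $\sigma(f)^2=\sum_{T\ne\emptyset}\hat f(T)^2$. We put
\[
\rho=k/n,\qquad D=\lfloor a\log n\rfloor .
\]
The hypotheses of Theorem~\ref{thm:main} force $s\ge1/c$ and $n\ge2^{2/c}$. We choose $c$ after all other absolute constants. We may therefore assume that $s$ and $n$ are sufficiently large and that $D\le\log^2n$.

We use the Paley--Zygmund inequality $\Pr[Z\ge\frac12\E Z]\ge(\E Z)^2/(4\E Z^2)$ for $Z\ge0$. Bonami's inequality \cite[Chapter 9]{OD14} states that $\E_\QQ P^4\le9^D(\E_\QQ P^2)^2$ for polynomials $P$ of degree at most $D$. Together they give
\begin{equation}\label{eq:bonami}
\Pr_\QQ\left[P^2\ge\tfrac12\E_\QQ P^2\right]\ge\tfrac14\,9^{-D}.
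\end{equation}

\subsection{Computational model}

Circuits have fan-in two, may use constants, and output integers in binary. Our success criteria are invariant under scaling, so rational-valued statistics are included after clearing a common denominator. We use the following upper bound.

\begin{theorem}[{\cite[Theorem 1.22 and Section 6.1]{KM26}}]\label{thm:KM}
Fix an integer $w\ge2$ and $\lambda_1>0$ with $\lambda_1^2>128\cdot2^{-w}$, and let $k\ge\lambda_1\sqrt n$. Let $F_v(X)=\sum_H\sum_\phi X^{\phi(H)}$, where $H$ ranges over connected graphs on $[v]$ of treewidth at most $w$ and $\phi$ over injections $[v]\to[n]$. If $v\to\infty$ and $v\le\log n/(5\log\log n)$, then $F_v$ strongly separates $\PP$ from $\QQ$. For $v=\lfloor\sqrt{\log n}\rfloor$, so does a reweighting of $F_v$ with integer coefficients that is computed by a fixed sequence of $n^{w+1+o(1)}$ arithmetic operations.
\end{theorem}
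\noindent The integers in this computation have polylogarithmic length, and the degree is $O(wv)$. This gives \eqref{eq:upper}.

\subsection{Graph minors}

A \emph{model} of $F$ in $H$ is a family of disjoint connected vertex sets of $H$, called \emph{branch sets} and indexed by $V(F)$, such that the branch sets of adjacent vertices are joined by an edge. If a model exists, then $F$ is a \emph{minor} of $H$. The \emph{minor density} $\md(H)$ is the maximum of $e(F)/v(F)$ over nonempty minors $F$. Discarding the branch sets that meet a set $J$ shows that
\begin{equation}\label{eq:delete}
\md(H-J)\ge\md(H)-|J|.
\end{equation}

\begin{theorem}[Kostochka \cite{Kos84}, Thomason \cite{Tho84}]\label{thm:KT}
There is an absolute constant $c_0>0$ such that, if $\md(H)\ge d\ge2$, then $H$ has a $K_h$ minor with $h\ge c_0d/\sqrt{\log d}$.
\end{theorem}

\begin{lemma}[Mader \cite{Mad68}]\label{lem:mader}
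If $d\ge1$ is an integer and $\md(H)\ge d$, then $H$ has a nonempty minor with at most $2d$ vertices and minimum degree at least $d$.
\end{lemma}

\begin{lemma}\label{lem:count}
There is an absolute constant $C_0\ge1$ such that, for $d\ge1$, the number of isomorphism classes of graphs with at most $v$ vertices, at most $M$ edges, and minor density at most $d$ is at most
\[
2^{C_0(v+M^{2/3}(dv)^{1/3})}.
\]
\end{lemma}
\noindent Both lemmas are proved in Appendix~\ref{app:comb}.

\section{Analysis of low-degree statistics}\label{sec:stats}

We work with the parameters of Theorem~\ref{thm:main}. Put $c_1=1/(8C_0)$. Call a graph \emph{thin} if its minor density is at most $c_1s$, and \emph{thick} otherwise. A thin graph on $v$ vertices has at most $c_1sv$ edges. By Lemma~\ref{lem:count},
\begin{equation}\label{eq:thin}
\#\{\text{isomorphism classes of thin graphs on $v$ vertices}\}\le2^{2C_0c_1sv}=\lambda^{-v/4}.
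\end{equation}
Define
\[
R(f)=\sum_{T\text{ thick}}\rho^{v(T)}|\hat f(T)| .
\]
We show that success at either task makes $R$ large, and then select a single thick graph.

\subsection{Detection}

\begin{lemma}\label{lem:det}
If $\Adv_k(f)>\lambda^2$, then $R(f)>n^{-3}\sigma(f)$.
\end{lemma}

\begin{proof}
We have $0\le\E_\PP X^T=\Pr[V(T)\subseteq C]\le\rho^{v(T)}$. A graph on $v$ vertices has at most $n^v$ copies in $K_n$, and $n\rho^2=\lambda^2$. Treating single edges separately and using \eqref{eq:thin},
\[
\sum_{T\ne\emptyset\text{ thin}}\rho^{2v(T)}\le\frac{\lambda^4}2+\sum_{v\ge3}\lambda^{7v/4}\le0.64\,\lambda^4 .
\]
By Cauchy--Schwarz, $|\E_\PP f-\E_\QQ f|\le0.8\lambda^2\sigma(f)+R(f)$. The claim follows because $\lambda^2\ge1/n$.
\end{proof}

\subsection{Recovery}

For $C\subseteq[n]$, let $f_C$ be the function obtained from $f$ by fixing all inputs inside $C$ to $+1$. If $f$ has cost at most $a$, then so does $f_C$. As in \cite{SW22,SW25}, we expand in the noise variables with the signal held fixed.

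\begin{lemma}\label{lem:rec}
If $f$ has degree at most $D$ and $\Corr^2(f(X),\1\{1\in C\})>16\rho\lambda^2$, then $R(f_C)>n^{-3}\sigma(f_C)$ for some $C$.
\end{lemma}

\begin{proof}
Suppose that $R(f_C)\le n^{-3}\sigma(f_C)$ for all $C$. Write $\E_0$ for expectation conditional on $1\notin C$, and put
\[
\mu=\E[f\mid1\in C]-\E_0f=\sum_{T:\,1\in V(T)}\rho^{v(T)-1}\hat f(T).
\]
Below, $S$ ranges over connected edge sets with $1\in V(S)$ and $|S|\le D$. If $C\cap V(S)=\emptyset$, then $\widehat{f_C}(S)=\sum_{U\subseteq\binom C2}\hat f(S\cup U)$. Hence
\[
\E\bigl[\widehat{f_C}(S)\mid C\cap V(S)=\emptyset\bigr]=\sum_{U:\,V(U)\cap V(S)=\emptyset}\rho^{v(U)}\hat f(S\cup U).
\]
Splitting each $T$ into the component of vertex $1$ and the rest gives
\[
\mu=\sum_S\rho^{v(S)-1}\E\bigl[\widehat{f_C}(S)\mid C\cap V(S)=\emptyset\bigr].
\]
Given $1\notin C$, the conditioning event has probability $(1-\rho)^{v(S)-1}\ge1/2$. Therefore
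\[
|\mu|\le2\E_0\sum_S\rho^{v(S)-1}|\widehat{f_C}(S)| .
\]
A graph on $v$ vertices has at most $vn^{v-1}$ copies containing vertex $1$. By \eqref{eq:thin},
\[
\sum_{S\text{ thin}}\rho^{2(v(S)-1)}\le2\lambda^2+\sum_{v\ge3}v\lambda^{7v/4-2}\le3\lambda^2.
\]
So the thin $S$ contribute at most $\sqrt3\lambda\sigma(f_C)$ to the inner sum. The thick $S$ contribute at most $R(f_C)/\rho\le n^{-2}\sigma(f_C)$. Thus $|\mu|\le4\lambda\E_0\sigma(f_C)$.

By the law of total variance, $\Var f\ge(1-\rho)\E_0\sigma(f_C)^2$. We conclude that
$\Corr^2=\rho(1-\rho)\mu^2/\Var f\le16\rho\lambda^2$.
\end{proof}

\subsection{Selecting a pattern}

\begin{lemma}\label{lem:pattern}
There is an absolute constant $C_1$ with the following property. If $f$ has degree at most $D$ and $R(f)>n^{-3}\sigma(f)$, then some thick graph $H$ satisfies
\[
\kappa_H(f)\ge n^{-b},\qquad\text{where } b=C_1a\sqrt{\md(H)/s}\ge a .
\]
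\end{lemma}

\begin{proof}
We have $R(f)/\sigma(f)=\sum_H\lambda^{v(H)}\kappa_H(f)$. The sum is over isomorphism classes of thick graphs with at most $D$ edges and no isolated vertices. Group these by $v=v(H)$ and $d=\lceil\md(H)\rceil$. There are at most $2D^2\le n$ groups, so one group contributes more than $n^{-4}$.

By Lemma~\ref{lem:count} and $s\ge2C_0$, the size of this group times $\lambda^v$ is at most $2^\Phi$, where
\[
\Phi=C_0D^{2/3}(dv)^{1/3}-sv/2 .
\]
If $\Phi>0$, then $v<(2C_0/s)^{3/2}Dd^{1/2}$. Substituting this in the first term shows that, in every case, $\Phi\le C_0\sqrt{2C_0}\,D\sqrt{d/s}$. Some $H$ in the group therefore has
\[
\kappa_H(f)\ge n^{-4-C_0\sqrt{2C_0}\,a\sqrt{d/s}} .
\]
Since $d\le2\md(H)$, $\md(H)/s>c_1$, and $a\ge1$, the claim holds for large enough $C_1$.
\end{proof}

\section{Robust encodings of clique problems}\label{sec:robust}

In this section, $H$ is a graph with $v$ vertices, none of them isolated.

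\subsection{Fractures and labelings}

A \emph{$t$-coloring} of $H$ is a map $\chi$ from a subset of $V(H)$ to $[t]$. It need not be proper. Let $\comp(\chi)$ be the total number of connected components of the subgraphs induced by the color classes.

\begin{definition}
A \emph{fracture} of $H$ is a graph $H'$ without isolated vertices, together with a homomorphism $\psi:H'\to H$ that is bijective on edges. Its \emph{excess} is $v(H')-v\ge0$.

Given $\chi$ and a $t$-partite graph $\Gamma$, a \emph{labeling} of the fracture assigns a vertex of $\Gamma_i$ to each $x'\in V(H')$ with $\chi(\psi(x'))=i$. We require that adjacent labeled vertices of $H'$ have labels that are equal or adjacent in $\Gamma$.
\end{definition}

Each $\Gamma_i$ is an independent set, so adjacent vertices of the same color must have equal labels.

\begin{lemma}\label{lem:fracture}
Let $H'$ have $v+g$ vertices. At most $(v+g)^{2g}|\Aut(H)|$ maps $\psi$ make $H'$ a fracture of $H$. Each such fracture has at most $m^{\comp(\chi)+g}$ labelings.
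\end{lemma}

\begin{proof}
The fibers of $\psi$ partition $V(H')$ into $v$ blocks. Order $V(H')$. The partition is determined by the $g$ vertices that are not first in their block, together with the first vertex of the block of each. This gives at most $(v+g)^{2g}$ partitions. Two fracture maps with the same fibers differ by an automorphism of $H$.

For the second claim, let $N$ be the number of colored vertices of $H$. Choose a spanning tree in each monochromatic component. These trees have $N-\comp(\chi)$ edges in total. Their preimages in $H'$ form a forest, since a cycle would map to a closed walk in a tree with no repeated edge. At most $N+g$ vertices of $H'$ receive labels, so this forest divides them into at most $\comp(\chi)+g$ components. A labeling is constant on each component.
\end{proof}

\begin{definition}
Let $\Pi$ be $\Clique(t,r)$ or $\Dense(t)$. A $t$-coloring is \emph{$g_0$-robust for $\Pi$} if, for every no-instance $\Gamma$, no fracture of excess less than $g_0$ has a labeling.
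\end{definition}

\subsection{Robust colorings from minors}

In both constructions below we color only the branch sets of a model, giving each branch set a single color. Given a labeled fracture, call a branch set \emph{intact} if each of its vertices has exactly one preimage. If the excess is $g$, then all but at most $g$ branch sets are intact. An intact branch set is connected, so it carries a single label. If two intact branch sets have different colors and are joined by an edge, then their labels are adjacent in $\Gamma$.

\begin{lemma}\label{lem:robust-clique}
Every model of $K_h$ in $H$ with $h\ge t$ supports a coloring $\chi$ with $\comp(\chi)=t$ that is $r\lfloor h/t\rfloor$-robust for $\Clique(t,r)$.
\end{lemma}

\begin{proof}
Give each color to $\lfloor h/t\rfloor$ branch sets. Every color class is then connected. Suppose a fracture of excess less than $r\lfloor h/t\rfloor$ has a labeling. Fewer than $r$ colors have no intact branch set. Choosing one intact branch set for each remaining color gives a clique of $\Gamma$ with more than $t-r$ vertices.
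\end{proof}

\begin{lemma}\label{lem:robust-dense}
Let $F$ have $q\le2d$ vertices and minimum degree at least $d$, where $16\le t\le d$. Every model of $F$ in $H$ supports a coloring $\chi$ with $\comp(\chi)\le2d$ that is $(d/4)$-robust for $\Dense(t)$.
\end{lemma}

\begin{proof}
Divide the $q$ branch sets among the $t$ colors as evenly as possible. Each color is used at least once and at most $2q/t$ times, and $\comp(\chi)\le q$.

Suppose a fracture of excess less than $d/4$ has a labeling. At least $qd/2-qd/4\ge q^2/8$ edges of $F$ join intact branch sets. At most $q^2/t\le q^2/16$ edges of $F$ are monochromatic. So at least $q^2/16$ edges join intact branch sets of different colors.

Choose one branch set of each color, independently and uniformly. Each of these edges has both ends chosen with probability at least $(t/2q)^2$. For some outcome, the labels of the chosen intact branch sets therefore span at least $t^2/64$ edges of $\Gamma$.
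\end{proof}

\section{Worst-case to average-case reduction}\label{sec:reduction}

The following is the main step. It makes no reference to the planted distribution.

\begin{proposition}\label{prop:reduction}
Let $n$ exceed a sufficiently large absolute constant, and let $1\le a\le\log n$ and $b\ge a$. Suppose $f$ has cost at most $a$ and $\kappa_H(f)\ge n^{-b}$. Then there is a set $J\subseteq V(H)$ with $|J|\le9b$ for which the following holds.

Let $\Pi$ be $\Clique(t,r)$ or $\Dense(t)$, with $t\le\log n$ and $m\le n^{1/50}$. Suppose $H$ has a coloring $\chi$ that leaves $J$ uncolored and is $g_0$-robust for $\Pi$, where
\[
g_0\ge100b,\qquad\comp(\chi)\le8g_0 .
\]
Then $\Pi$ has a circuit of size $n^{12a}$.
\end{proposition}

We prove this in Sections~\ref{sec:spread}--\ref{sec:circuit}. For the analysis, rescale $f$ so that $\sigma(f)=1$. Write $V=V(H)$, $v=|V|$, $\kappa=\kappa_H(f)$, and $A=|\Aut(H)|$. Since $\kappa>0$, we have $e(H)\le D\le\log^2n$ and $v\le2D$.

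\subsection{A spread family of large coefficients}\label{sec:spread}

For a map $\phi:V\to[n]$, put $\xi(\phi)=|\hat f(\phi(H))|$ if $\phi$ is injective, and $\xi(\phi)=0$ otherwise. For uniformly random $\phi$,
\[
\E\xi=A\kappa n^{-v/2},\qquad\E\xi^2\le An^{-v}.
\]
Let $\sS=\{\phi:\xi(\phi)\ge\frac12A\kappa n^{-v/2}\}$. By Paley--Zygmund, $|\sS|\ge\kappa^2n^v/4$.

Choose a largest set $J\subseteq V$ admitting a map $\phi_0:J\to[n]$ for which
\[
\sS'=\{\phi\in\sS:\phi|_J=\phi_0\}\quad\text{satisfies}\quad|\sS'|\ge n^{-3|J|/4}|\sS| .
\]
The empty set qualifies, so $J$ exists. Since $|\sS'|\le n^{v-|J|}$, we have $n^{|J|/4}\le4n^{2b}$. Hence $|J|\le9b$, and
\begin{equation}\label{eq:size}
|\sS'|\ge\tfrac14\kappa^2n^{v-7b}.
\end{equation}
By the maximality of $J$, for every $I\subseteq V\setminus J$ and every $\phi\in\sS'$,
\begin{equation}\label{eq:spread}
|\{\phi'\in\sS':\phi'|_I=\phi|_I\}|\le n^{-3|I|/4}|\sS'| .
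\end{equation}
Put $v'=v-|J|$, $p=n^{-1/2}$, and
\[
\theta=Ap^{v'}n^{-12b}.
\]

\subsection{The randomized test}

A \emph{tag} is a pair $(x,\ell)$ with $x\in V$, where $\ell\in\Gamma_{\chi(x)}$ if $x$ is colored and $\ell=*$ otherwise. There are at most $vm\le1/p$ tags. On input $\Gamma$, one trial proceeds as follows.

\begin{enumerate}
\item For $x\in J$, give the vertex $\phi_0(x)\in[n]$ the tag $(x,*)$. Give every other vertex of $[n]$ at most one tag, independently, so that each tag $(x,\ell)$ with $x\notin J$ has probability $p$.
\item For each edge $xy$ of $H$, let $E_{xy}\subseteq\binom{[n]}2$ consist of the pairs with tags $(x,\ell)$ and $(y,\ell')$ such that one of $\ell,\ell'$ is $*$, or $\ell=\ell'$, or $\ell\ell'\in E(\Gamma)$. These sets are pairwise disjoint.
\item Draw $X\sim\QQ$. For $W\subseteq E(H)$, let $X_{(W)}$ be $X$ with all entries in $\bigcup_{xy\in W}E_{xy}$ negated. Compute
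\[
\Delta=2^{-e(H)}\sum_{W\subseteq E(H)}(-1)^{|W|}f(X_{(W)}).
\]
\item Accept if $\Delta^2\ge\theta$.
\end{enumerate}

Say that $T$ \emph{survives} if $|T\cap E_{xy}|$ is odd for every edge $xy$ of $H$. Step 3 multiplies the monomial $X^T$ by $\prod_{xy}\frac12(1-(-1)^{|T\cap E_{xy}|})$. Thus, for fixed tags,
\begin{equation}\label{eq:parseval}
\Delta=\sum_{T\text{ survives}}\hat f(T)X^T,\qquad\E_X\Delta^2=\sum_{T\text{ survives}}\hat f(T)^2 .
\end{equation}

\begin{lemma}\label{lem:yes}
On a yes-instance, the trial accepts with probability at least $n^{-4a}$.
\end{lemma}

\begin{proof}
Fix a $t$-clique of $\Gamma$. For colored $x$, let $\ell_x$ be its vertex in $\Gamma_{\chi(x)}$. For uncolored $x$, let $\ell_x=*$. Call $\phi\in\sS'$ \emph{good} if $\phi(x)$ has tag $(x,\ell_x)$ for all $x\in V$, and let $Z$ count the good maps. Then $\E Z=|\sS'|p^{v'}$.

Suppose $\phi,\phi'\in\sS'$ agree outside $J$ on exactly the set $I$. The probability that both are good is either $0$ or $p^{2v'-|I|}$. By \eqref{eq:spread},
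\[
\frac{\E Z^2}{(\E Z)^2}\le\sum_{I\subseteq V\setminus J}\left(\frac{n^{-3/4}}p\right)^{|I|}=(1+n^{-1/4})^{v'}\le2 .
\]
So $Z\ge\frac12\E Z$ with probability at least $1/8$.

If $\phi$ is good, then $\phi(H)$ has exactly one pair in each $E_{xy}$, so it survives. Distinct good maps give distinct edge sets, because the tags recover $\phi$ from its image. When $Z\ge\frac12\E Z$, equations \eqref{eq:size} and \eqref{eq:parseval} therefore give
\[
\E_X\Delta^2\ge\frac{|\sS'|p^{v'}}2\cdot\frac{A^2\kappa^2n^{-v}}4\ge\frac{Ap^{v'}n^{-11b}}{32}\ge2\theta .
\]
The polynomial $\Delta$ has degree at most $D$. By \eqref{eq:bonami}, the trial accepts with probability at least $9^{-D}/32\ge n^{-4a}$.
\end{proof}

\begin{lemma}\label{lem:no}
On a no-instance, the trial accepts with probability at most $n^{-12a}$.
\end{lemma}

\begin{proof}
Fix $T$ with $|T|\le D$. If $T$ survives, it has a subset $T'$ consisting of one pair from each $E_{xy}$. The first coordinates of the tags make $T'$ a fracture of $H$, and the second coordinates form a labeling. By robustness, its excess $g$ is at least $g_0$.

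We take a union bound over $T'$, the fracture map, and the labeling. There are at most $2^D$ choices of $T'$, and $T'$ determines $g$. Since $v+g\le2D$ and $\comp(\chi)\le8g$, Lemma~\ref{lem:fracture} leaves at most $(2D)^{2g}A\,m^{9g}$ choices for the rest. Only choices in which each $x\in J$ has the single preimage $\phi_0(x)$ can occur. Each of these prescribes the tags of $v'+g$ other vertices, so it occurs with probability at most $p^{v'+g}$.

For large $n$ we have $4D^2m^9p\le n^{-1/4}$, and $2^D\le n^b$. Hence
\[
\Pr[T\text{ survives}]\le2^DAp^{v'}n^{-g_0/4}\le Ap^{v'}n^{-24b}=\theta n^{-12b}.
\]
The empty set never survives, and $\sum_{T\ne\emptyset}\hat f(T)^2=1$. By \eqref{eq:parseval}, $\E\Delta^2\le\theta n^{-12b}$. Markov's inequality and $b\ge a$ finish the proof.
\end{proof}

\subsection{Derandomization}\label{sec:circuit}

Run $\lceil n^{4a+3}\rceil$ independent trials, and answer yes if at least $n^3/2$ accept. The expected number of accepting trials is at least $n^3$ on a yes-instance and at most $1$ on a no-instance. By Chernoff bounds, the error probability is $2^{-\Omega(n^3)}$. There are at most $2^{(tm)^2}\le2^n$ instances. The tags and the vectors $X$ are drawn independently of the edges of $\Gamma$, so some fixed choice of them is correct on every instance.

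Hard-wire that choice. Each entry of each $X_{(W)}$ then depends on at most one input bit. A trial uses at most $2^D\le n^a$ copies of the circuit for $f$. It adds their outputs with signs, and compares the absolute value of the sum with a fixed integer. The total size is $O(n^{6a+5})\le n^{12a}$. This proves Proposition~\ref{prop:reduction}.\qed

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:recovery}}

By Lemma~\ref{lem:det} or Lemma~\ref{lem:rec}, some function of cost at most $a$, which we again call $f$, has $R(f)>n^{-3}\sigma(f)$. Take $H$ and $b$ from Lemma~\ref{lem:pattern}, and write $d_0=\md(H)>c_1s$. For small enough $c$,
\[
b=C_1a\sqrt{d_0/s}\le C_1c\sqrt{sd_0}\le d_0/1000 .
\]
Let $J$ be given by Proposition~\ref{prop:reduction}, and put $d=\lceil d_0/2\rceil$. By \eqref{eq:delete}, $\md(H-J)\ge d_0-9b\ge d$. In both parts of the theorem, $t\le s\le\log n$. It remains to find the colorings.

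For (i), Theorem~\ref{thm:KT} gives a model of $K_h$ in $H-J$ with $h\ge c_0\sqrt d\cdot\sqrt{d/\log d}$. The function $x/\log x$ is increasing for $x\ge3$, and $d\ge d_0/2\ge c_1s/2$. So, for an absolute constant $c_2>0$,
\[
h\ge c_2\sqrt{\frac{d_0}s}\cdot\frac s{\sqrt{\log s}}\ge\frac{c_2}c\sqrt{\frac{d_0}s}\cdot\frac{(t+a)t}r .
\]
For small $c$ this is at least $t$. Lemma~\ref{lem:robust-clique} then gives a $g_0$-robust coloring with $\comp(\chi)=t$ and
\[
g_0=r\left\lfloor\frac ht\right\rfloor\ge\frac{c_2}{2c}\sqrt{\frac{d_0}s}\,(t+a)\ge\max\{t,100b\}.
\]

For (ii), we have $t\le cs\le d$. Apply Lemma~\ref{lem:mader} to $H-J$, and then Lemma~\ref{lem:robust-dense}. This gives a $g_0$-robust coloring with $g_0=d/4\ge d_0/8\ge100b$ and $\comp(\chi)\le2d=8g_0$.

In both cases Proposition~\ref{prop:reduction} supplies the circuit.\qed

\section{Consequences for runtime exponents}

\subsection{The square-root threshold}

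\begin{proof}[Proof of Corollary~\ref{cor:W}]
Choose $t$ such that $\Clique(t,1)$ has no circuits of size $O(m^{600a})$. For infinitely many $m$, it then has no circuit of size $n^{12a}$, where $n=m^{50}$. Choose $\lambda_0$ so that $(t+a)t\le cs/\sqrt{\log s}$ and $a\le cs$ for all $s\ge\log(1/\lambda_0)$. For these $n$, both bounds follow from part (i) of Theorems~\ref{thm:main} and~\ref{thm:recovery}. The remaining claims follow because $a$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fourier}]
Take $t$ and $n$ as in the preceding proof, with $n$ large. Put $\eta=1/(400t)$ and $h_0=400t(t+a)$. Suppose $\kappa_H(f)\ge n^{-b}$ with $b=\eta h\ge a$. The set $J$ of Proposition~\ref{prop:reduction} has at most $9b\le h/2$ vertices, so $H-J$ has a $K_{\lceil h/2\rceil}$ minor. Lemma~\ref{lem:robust-clique} gives a $g_0$-robust coloring with $g_0\ge h/(4t)=100b$ and $\comp(\chi)=t\le g_0$. Proposition~\ref{prop:reduction} now gives a circuit of size $n^{12a}$ for $\Clique(t,1)$, a contradiction.
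\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
Fix $\lambda$, and take $F_v$ from Theorem~\ref{thm:KM} with $\lambda_1=\lambda/2$ and $w$ large enough. Consider a graph $H$ on $[v]$ and a choice of sign for each of its edges. The injections $\phi$ for which $X$ has these signs on $\phi(H)$ are the $v$-cliques of a graph on $[v]\times[n]$. Each edge of that graph depends on at most one entry of $X$. So $F_v$ is a signed sum of $O_v(1)$ clique counts and has circuits of size $O_v(n^{a+2})$. Letting $v\to\infty$ slowly enough gives $\tLD(\lambda)\le a+3$.
\end{proof}

\subsection{The optimal exponent}\label{sec:tight}

\begin{proof}[Proof of Corollary~\ref{cor:PC}]
The upper bound is \eqref{eq:upper}. Fix $\varepsilon\in(0,c)$, to be chosen in terms of $\delta$. Put $s_0=\log(1/\lambda)$, $a=\varepsilon s_0$, and $t=\lfloor cs_0\rfloor$. For small $\lambda$ we have $a\ge1$ and $t\ge16$. Suppose $\tLD(\lambda)<a$. By Theorem~\ref{thm:main}(ii), $\Dense(t)$ has circuits of size $m^{600a}$ for all large $m$.

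Let $G$ be a graph on $N$ vertices, and put $\ell=\lceil128(\log N)/t\rceil$. Take $t$ disjoint blocks of $\lfloor N/t\rfloor$ vertices. Let $\Gamma_i$ consist of the $\ell$-subsets of block $i$. Join two subsets from different blocks if all $\ell^2$ edges between them are present in $G$.

If $G\sim\QQ_N$, then $\Gamma$ fails to be a no-instance with probability at most
\[
N^{\ell t}\,2^{t^2}\,2^{-\ell^2t^2/64}\le2^{t^2}N^{-\ell t}=o(1).
\]
If $G$ has a planted clique of size at least $300\log N$, then for large $N$ each block contains at least $2\ell$ clique vertices in expectation. By Chebyshev's inequality, all $t$ blocks contain at least $\ell$ with probability $1-o(1)$. In that case $\Gamma$ is a yes-instance.

Since $m\le N^\ell$, we obtain a test with error $o(1)$ and circuit size $N^{O(a\ell)}=N^{O(\varepsilon\log N)}$, with an absolute implied constant. For small enough $\varepsilon$ this contradicts Conjecture~\ref{conj:PC}.
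\end{proof}

\subsection{Smaller cliques}

We use the quasilinear PCP theorem \cite{BS08,Din07}. It gives a constant $\varepsilon\in(0,1)$ and a polynomial-time map from 3-CNF formulas with $L$ clauses to 3-CNF formulas with $M=L\,\mathrm{polylog}(L)$ clauses. Satisfiable formulas map to satisfiable formulas. If the input is unsatisfiable, then every assignment violates at least $\varepsilon M$ clauses of the output.

\begin{proof}[Proof of Corollary~\ref{cor:SH}]
Suppose the conclusion fails for all large $n$. Fix $\gamma\in(\beta,\alpha)$. Given $L$, choose the least $n$ for which $t=\lfloor(\log n)^\gamma\rfloor$ satisfies $t\log n\ge300M$. Then $\log n=\Theta(M^{1/(1+\gamma)})$ and $t\le M$ for large $L$.

Divide the $M$ clauses into $t$ groups of size at most $2M/t$. Let $\Gamma_i$ consist of the satisfying assignments to the variables of group $i$, and join consistent assignments from different groups. Each part has at most $2^{6M/t}\le n^{1/50}$ vertices. Pad the parts to equal size with isolated vertices.

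A satisfiable formula gives a $t$-clique. Put $r=\lfloor\varepsilon t/2\rfloor$. A clique with more than $t-r$ vertices gives an assignment violating fewer than $\varepsilon M$ clauses. So we have reduced 3-SAT to $\Clique(t,r)$.

With $a=(\log n)^\beta$, we have $(t+a)t/r=O((\log n)^\gamma)$, while $s\ge(\log n)^\alpha$. Theorem~\ref{thm:main}(i) therefore applies for large $n$. It yields circuits for 3-SAT of size
\[
n^{O(a)}=2^{O(M^{(1+\beta)/(1+\gamma)})},
\]
contradicting Conjecture~\ref{conj:SH}.
\end{proof}

\appendix

\section{Combinatorial estimates}\label{app:comb}

\subsection{Proof of Lemma~\ref{lem:mader}}

Among the nonempty minors $F$ of $H$ with $e(F)\ge d\,v(F)$, choose one minimizing $v(F)+e(F)$. Then $e(F)=d\,v(F)$, and $F$ has no isolated vertices. Contracting an edge whose ends have $j$ common neighbors removes one vertex and $j+1$ edges. By minimality, $j\ge d$ for every edge. Some vertex has degree at most $2d$, and its neighborhood induces the required graph.\qed

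\subsection{Proof of Lemma~\ref{lem:count}}

A set of size $P$ has at most
\begin{equation}\label{eq:subsets}
\exp(3M^{2/3}P^{1/3})
\end{equation}
subsets of size at most $M$. For $M\ge P$ this follows from the bound $2^P$. For $0<M<P$ it follows from the bound $(eP/M)^M$ and the inequality $1+\ln y\le3y^{1/3}$ for $y\ge1$.

Fix $d$ and $M$. Let $N(v)$ be the number of classes in the lemma, including the graph with no vertices, so that $N(0)=1$. Consider such a graph $H$ with exactly $w$ vertices, where $1\le w\le v$. We describe $H$ by the following data:
\begin{itemize}
\item a minor $H'$ with at most $3v/4$ vertices;
\item one of at most $2^v$ auxiliary choices, which together with $H'$ and $w$ determines a set of at most $5dv$ candidate pairs;
\item the subset of the candidate pairs that are edges of $H$.
\end{itemize}
Take a maximal matching of $H$.

\paragraph{Case 1: the matching has at least $w/4$ edges.}
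Contract it to obtain $H'$, and record which vertices of $H'$ came from contractions. The candidate pairs are the matching edges and the at most four pairs above each edge of $H'$. There are at most $v+4dv\le5dv$ of them.

\paragraph{Case 2: the matching has fewer than $w/4$ edges.}
Let $U$ be the set of matched vertices, so $|U|<w/2$. Let $I$ be the set of non-isolated vertices outside $U$. By maximality, all their neighbors lie in $U$. Assign to each $x\in I$ a neighbor $\pi(x)$, and put $\mu_y=|\pi^{-1}(y)|$ for $y\in U$. Choose $\pi$ to minimize $\sum_y\mu_y^2$. Contract the edges $x\pi(x)$ and delete the isolated vertices of $H$. This gives a minor $H'$ on $U$.

Record the vector $(\mu_y)$. Its entries sum to at most $w-|U|$, so there are at most $\binom w{|U|}\le2^v$ choices. This determines $I$ and $\pi$ up to renaming.

Suppose $x\in I$ has $\pi(x)=y$ and is adjacent to some $y'\ne y$. Then $yy'\in E(H')$. Also $\mu_y\le\mu_{y'}+1$, since otherwise reassigning $x$ to $y'$ would decrease $\sum\mu_y^2$. Take as candidates the edges of $H'$, the pairs $x\pi(x)$, and all pairs $xy'$ meeting these two conditions. An edge $yy'$ of $H'$ accounts for at most $2\min\{\mu_y,\mu_{y'}\}+1$ pairs of the last kind. Since $\md(H')\le d$,
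\[
\sum_{yy'\in E(H')}\min\{\mu_y,\mu_{y'}\}=\sum_{j\ge1}e\bigl(H'[\{y:\mu_y\ge j\}]\bigr)\le d\sum_y\mu_y=d|I| .
\]
So there are at most $2d|U|+(2d+1)|I|\le3dv$ candidates.

\medskip
In both cases $H'$ has at most $M$ edges and minor density at most $d$. Summing over $w$ and the two cases, and using \eqref{eq:subsets},
\[
N(v)\le(1+2v2^v)\exp\bigl(3M^{2/3}(5dv)^{1/3}\bigr)\,N(\lfloor3v/4\rfloor).
\]
Take logarithms and iterate. The resulting geometric series converge, which gives $\log N(v)=O(v+M^{2/3}(dv)^{1/3})$.\qed

\end{document}
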